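\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
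\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Kato problem with scalar and matrix weights]{The Kato square root problem for degenerate elliptic operators with scalar and matrix weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the Kato square root problem for divergence form operators whose ellipticity is governed by Muckenhoupt weights. This is the $L^2$ estimate on which the regularity problem for block operators rests. For matrix weights the answer is negative in every dimension $n\ge2$. The domain of the square root and the form domain can be incomparable, even for real coefficients and a diagonal weight with $A_2$ characteristic arbitrarily close to one. For a scalar weight $w\in A_2$ the answer is positive in $L^2(v)$ for every $v\in A_\infty$, which extends the case $v=w$ due to D.~Cruz-Uribe and C.~Rios. The counterexample comes from a new equivalence: for any uniformly elliptic matrix independent of the transversal variable, block or not, the $L^2$ regularity problem amounts to a Kato estimate with exponential weights.
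\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of boundary value problems for elliptic operators with block structure starts from the solution of Kato's conjecture in \cite{AHLMT}. That theorem gives the $L^2$ estimate for the regularity problem, from which Mayboroda \cite{May} obtained solvability in $L^p$, and Chen, Martell and Prisuelos-Arribas \cite{CMP} obtained solvability in weighted Lebesgue spaces. For operators which degenerate like a scalar $A_2$ weight, as in \cite{FKS}, the same program has been carried out in \cite{CR,ARR,CMR,ACMP}. Each time, the square root estimate in $L^2$ is the step on which the others depend.

In this article we ask how far that step survives when the degeneracy is described by general Muckenhoupt weights, scalar or matrix valued. We begin with the setting. Let $n\ge2$. A \emph{weight} on $\R^n$ is a locally integrable function which is positive a.e. A \emph{matrix weight} is a function $W$ with values in the positive definite $n\times n$ matrices such that $W$ and $W^{-1}$ are locally integrable. A measurable complex matrix $B$ is \emph{uniformly elliptic} if, for some $0<\lambda\le\Lambda<\infty$,
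\[
\Re B(x)\xi\cdot\bar\xi\ge\lambda|\xi|^2,\qquad |B(x)\xi|\le\Lambda|\xi|,\qquad \xi\in\mathbb C^n,\ \text{a.e. }x\in\R^n.
\]
In that case we call $A=W^{1/2}BW^{1/2}$ a \emph{$W$-elliptic} matrix. We say that $A$ has \emph{angle} $\theta$ if $|\Im A\xi\cdot\bar\xi|\le\tan\theta\,\Re A\xi\cdot\bar\xi$ for all $\xi$. Given a weight $v$, write
\[
\|f\|_v:=\|f\|_{L^2(v)},\qquad \|\nabla f\|_W:=\|W^{1/2}\nabla f\|_{L^2(\R^n)},\qquad
\af(f,g):=\int_{\R^n}A\nabla f\cdot\overline{\nabla g}\,dx,
\]
and let $\V\subset L^2(v)$ be the completion of $C_c^\infty(\R^n)$ for the norm $\|f\|_v+\|\nabla f\|_W$. The form $\af$ on $\V$ defines a maximal accretive operator $L=-v^{-1}\dv(A\nabla)$ in $L^2(v)$. The Kato problem asks whether
\begin{equation}\label{Kato}
D(\sqrt L)=\V\qquad\text{and}\qquad \|\sqrt Lf\|_v\approx\|\nabla f\|_W .
\end{equation}
We agree that $\|\sqrt Lf\|_v=\infty$ when $f\notin D(\sqrt L)$.

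The function $u(x,t)=e^{-t\sqrt L}f(x)$ solves the block equation $\dv_x(A\nabla_xu)+v\,\partial_t^2u=0$ in $\R^{n+1}_+$, and \eqref{Kato} yields the regularity estimate
\begin{equation}\label{block}
\sup_{t>0}\big(\|\partial_tu(\cdot,t)\|_v+\|\nabla_xu(\cdot,t)\|_W\big)\lesssim\|\nabla f\|_W,\qquad f\in\V.
\end{equation}
Conversely, \eqref{block} implies $\|\sqrt Lf\|_v\lesssim\|\nabla f\|_W$. The basic known result is the following; the case $w\equiv1$ is \cite{AHLMT}.

\begin{theorem}[\cite{CR}]\label{thm:CR}
If $w\in A_2$, $W=wI$ and $v=w$, then \eqref{Kato} holds for every $W$-elliptic matrix, with constants depending only on $n$, $\lambda$, $\Lambda$ and $[w]_{A_2}$.
\end{theorem}

This theorem has two restrictions. The matrix must degenerate at the same rate in all directions, and the Hilbert space must carry the same weight as the matrix. In particular, it does not cover $-\dv(A\nabla)$ in $L^2(\R^n)$. Brocchi and Ros\'en \cite{BR1,BR2} have studied \eqref{Kato} for pairs $(v,W)$. They prove it, or its inhomogeneous version, when a change of variables reduces the pair to a single weight on Euclidean space or on a manifold with controlled geometry, and this includes two-weight results on the line. These works leave open the natural class of matrix weights, namely the class $A_2$ of Treil and Volberg \cite{TV}. It is defined by
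\[
[W]_{A_2}:=\sup_Q\bigg\|\Big(\fint_QW\,dx\Big)^{1/2}\Big(\fint_QW^{-1}\,dx\Big)^{1/2}\bigg\|^2<\infty,
\]
where $Q$ runs over all cubes. For a scalar weight $\omega$ we set
\[
W_\omega:=\diag(\omega^{-1},\dots,\omega^{-1},\omega),\qquad\text{so that}\qquad [W_\omega]_{A_2}=[\omega]_{A_2}.
\]

Our main result is that the Kato problem has a negative answer for matrix $A_2$ weights.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $v\equiv1$ and $0<\theta<\pi/2$.
\begin{enumerate}
\item[(i)] Let $\omega(x)=\max_i|x_i|$, so that $W_\omega\in A_2$. There is a real $W_\omega$-elliptic matrix of angle $\theta$ for which no estimate $\|\sqrt Lf\|_{L^2(\R^n)}\le C\|\nabla f\|_{W_\omega}$, $f\in C_c^\infty(\R^n)$, holds.
\item[(ii)] Let $\varepsilon>0$. There is a weight $\omega$, independent of $\theta$, positive and continuous away from the origin, equal to $1$ outside the unit ball, and with $[W_\omega]_{A_2}<1+\varepsilon$, such that for some real $W_\omega$-elliptic matrix of angle $\theta$,
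\[
\V\not\subset D(\sqrt L)\qquad\text{and}\qquad D(\sqrt L)\not\subset\V .
\]
\end{enumerate}
In both cases the regularity estimate \eqref{block} fails.
\end{theorem}

The constants $\lambda,\Lambda$ of these examples depend only on $\theta$. In the plane and for $\theta=\pi/4$, the matrix in (i) is simply
\[
A(x)=\begin{pmatrix}1/\omega(x)&\sgn x_1\\ -\sgn x_1&\omega(x)\end{pmatrix},\qquad \omega(x)=\max\{|x_1|,|x_2|\}.
\]
Thus the failure found by McIntosh \cite{Mc72} for abstract sectorial forms occurs for very elementary differential operators. Replacing $v\equiv1$ by $v=(\det W)^{1/n}$ or $v=\|W\|$, both of which reduce to $w$ when $W=wI$, does not help; see Remark \ref{rem:otherv}.

The second restriction in Theorem \ref{thm:CR}, on the contrary, can be removed.

\begin{theorem}\label{thm:scalar}
Let $w\in A_2$, $W=wI$ and $v\in A_\infty$. Then \eqref{Kato}, and hence \eqref{block}, hold for every $W$-elliptic matrix. The constants depend only on $n$, $\lambda$, $\Lambda$, $[w]_{A_2}$ and the $A_\infty$ constants of $v$.
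\end{theorem}

No relation between $v$ and $w$ is assumed. With $v\equiv1$ we obtain the Kato estimate for $-\dv(A\nabla)$ in unweighted $L^2$, for every scalar $A_2$ degeneracy. The hypothesis $v\in A_\infty$ cannot be weakened to doubling when $n\ge3$; see Remark \ref{rem:doubling}.

To prove Theorem \ref{thm:main} we relate the Kato problem in $\R^n$ to the regularity problem in the half-space $\R^n_+$ of the \emph{same} dimension. Write $x=(x',y)\in\R^{n-1}\times\R$, and let $B_0=B_0(x')$ be a uniformly elliptic $n\times n$ matrix independent of $y$. For $\varphi\in W^{1,2}(\R^{n-1})$ let $U_\varphi$ be the energy solution, that is, the unique solution of $\dv(B_0\nabla U)=0$ in $\R^n_+=\{y>0\}$ with $\nabla U\in L^2(\R^n_+)$ and trace $\varphi$. Its conormal derivative is the distribution given by
\[
\langle\partial_\nu U_\varphi,\psi(\cdot,0)\rangle:=\int_{\R^n_+}B_0\nabla U_\varphi\cdot\overline{\nabla\psi}\,dx,\qquad\psi\in C_c^\infty(\R^n).
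\]

\begin{theorem}\label{thm:equiv}
Let $B_0$ be a complex uniformly elliptic matrix independent of $y$. The following are equivalent.
\begin{enumerate}
\item[(a)] There is $C$ such that
\begin{equation}\label{Rellich}
\|\partial_\nu U_\varphi\|_{L^2(\R^{n-1})}\le C\|\nabla\varphi\|_{L^2(\R^{n-1})},\qquad\varphi\in C_c^\infty(\R^{n-1}).
\end{equation}
\item[(b)] There is $C$ such that, for every $\delta>0$, the operator $L_\delta=-e^{y/\delta}\dv(B_0\nabla)$ satisfies
\[
\|\sqrt{L_\delta}f\|_{L^2(e^{-y/\delta})}\le C\|\nabla f\|_{L^2(\R^n)},\qquad f\in C_c^\infty(\R^n).
\]
\end{enumerate}
\end{theorem}

The Rellich inequality \eqref{Rellich} is known to be equivalent to the $L^2$ non-tangential maximal estimate for $\nabla U_\varphi$, that is, to the solvability of $(R_2)$; see \cite{AA,AMM}. For block matrices it is the Kato estimate in $\R^{n-1}$. Theorem \ref{thm:equiv} says that it is a Kato estimate for all matrices. Since (b) is trivial for Hermitian $B_0$, one also recovers the classical Rellich inequality.

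The reason for the equivalence is that, as $\delta\to0$, the resolvents of $L_\delta$ become the operators which replace a function by a solution in the half-spaces $\{y>s\}$. Now, \eqref{Rellich} fails for the non-symmetric matrices of Kenig, Koch, Pipher and Toro \cite{KKPT,KR}. Exponential weights are far from $A_\infty$, but a change of variables moves the weight into the coefficients, and an anisotropic dilation then squeezes it into a set so thin that the $A_2$ condition hardly detects it. This gives Theorem \ref{thm:main}.

For Theorem \ref{thm:scalar} we use Theorem \ref{thm:CR} to decompose $f$ into pieces adapted to dyadic cubes, and we regroup them according to the size of $\ell(Q)(v(Q)/w(Q))^{1/2}$. This quantity need not decrease with the cube, but its dyadic level sets always satisfy a Carleson packing condition, and that is enough. The idea of treating a change of Hilbert space as an interpolation question goes back to \cite{AMN}, where bounded multiplicative changes are considered.

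The paper is organized as follows. Section \ref{sec:prelim} contains some operator theory and the example for which \eqref{Rellich} fails. Theorems \ref{thm:equiv}, \ref{thm:main} and \ref{thm:scalar} are proved in Sections \ref{sec:equiv}, \ref{sec:main} and \ref{sec:scalar}, respectively.

\section{Preliminaries and auxiliary results}\label{sec:prelim}

The letters $c,C$ denote positive constants which may change from line to line, and $\|\cdot\|_2$ is an unweighted $L^2$ norm. Let $v$, $W$, $A$ and $L$ be as in the introduction. Since $W^{-1}$ is locally integrable, $\|\nabla f\|_W$ controls $\nabla f$ in $L^1_{\rm loc}$. By Poincar\'e's inequality it follows that $\V$ is indeed a subspace of $L^2(v)$, contained in
\[
\dot\V:=\{f\in W^{1,1}_{\rm loc}(\R^n):\|\nabla f\|_W<\infty\}.
\]
The adjoint $L^*$ corresponds to the matrix $A^*$. We use two classical facts about operators associated with closed sectorial forms.

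\begin{proposition}[\cite{Mc86}, \cite{Ka}]\label{prop:abstract}\
\begin{enumerate}
\item[(i)] For every $f\in L^2(v)$, with constants depending at most on $\lambda$ and $\Lambda$,
\[
\|\sqrt Lf\|_v^2\approx\int_0^\infty\|rL(I+r^2L)^{-1}f\|_v^2\,\frac{dr}r.
\]
\item[(ii)] $D(\sqrt L)\subset\V$ if and only if $\V\subset D(\sqrt{L^*})$.
\end{enumerate}
\end{proposition}

It is convenient to extend the operators in (i) to $\dot\V$. For $r>0$ let
\[
\tn{g}_r^2:=r^{-2}\|g\|_v^2+\|\nabla g\|_W^2 .
\]
Given $f\in\dot\V$, the Lax--Milgram lemma provides a unique $z_rf\in\V$ such that
\begin{equation}\label{zr}
\af(z_rf,g)+r^{-2}\int_{\R^n}z_rf\;\bar g\,v\,dx=\af(f,g),\qquad g\in\V.
\end{equation}
We put $\Theta_rf:=r^{-1}z_rf$. If $f\in\V$, then \eqref{zr} says that $f-z_rf=(I+r^2L)^{-1}f$, and so $\Theta_rf=rL(I+r^2L)^{-1}f$.

\begin{lemma}\label{lem:split}
For $f\in\dot\V$ we have $\|\Theta_rf\|_v\le\tn{z_rf}_r\lesssim\|\nabla f\|_W$. Moreover, for every $f_0\in\V$,
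\begin{equation}\label{split}
\|\Theta_rf\|_v\lesssim r^{-1}\|f_0\|_v+\sup\big\{|\af(f-f_0,g)|:\ g\in C_c^\infty(\R^n),\ \tn{g}_r\le1\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Taking $g=z_rf$ in \eqref{zr} shows that $\tn{z_rf}_r\lesssim\sup_{\tn{g}_r\le1}|\af(f,g)|$, which gives the first assertion. For \eqref{split}, apply this bound to $f-f_0$, and note that $\|z_rf_0\|_v\le2\|f_0\|_v$ because $(I+r^2L)^{-1}$ is a contraction.
\end{proof}

The next example is due to \cite{KKPT} when $\theta=\pi/4$; see also \cite{KR}. To reach small angles we place the same type of equation in a re-entrant wedge and flatten the wedge. Given $0<\theta<\pi/2$, let $k=\tan\theta$ and $M=\cot2\theta$. Let $B_\theta$ be the matrix which acts on the variables $(x_1,y)$ as
\[
\begin{pmatrix}1&(M+k)\sgn x_1\\ (M-k)\sgn x_1&1+M^2\end{pmatrix}
\]
and as the identity on the remaining ones.

\begin{lemma}\label{lem:example}
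$B_\theta$ is real, uniformly elliptic and of angle $\theta$, and \eqref{Rellich} fails for $B_0=B_\theta$.
\end{lemma}

\begin{proof}
The displayed matrix equals
\[
S\begin{pmatrix}1&k\sgn x_1\\-k\sgn x_1&1\end{pmatrix}S^T,\qquad S=\begin{pmatrix}1&0\\M\sgn x_1&1\end{pmatrix},
\]
which proves the first three assertions. Using the principal square root, consider
\[
h(x):=\Re\Big(e^{i\theta}\big(y+(i-M)|x_1|\big)^{1/2}\Big),\qquad y\ge0.
\]
This function is continuous, and locally in $W^{1,2}$ up to the boundary. Since $\arg(i-M)=\pi-2\theta$, it is positive for $y>0$, it vanishes for $y=0$, and $\partial_yh(x',0)=c|x_1|^{-1/2}$ with $c>0$.

For $x_1>0$ we have $\dv(B_\theta\nabla h)=(\partial_1+M\partial_y)^2h+\partial_y^2h=0$, and the same holds for $x_1<0$ by symmetry. The flux $(B_\theta\nabla h)_1$ is odd in $x_1$, and its limit as $x_1\to0^+$ is
\[
\tfrac12y^{-1/2}\big(-\sin\theta-M\cos\theta+(M+k)\cos\theta\big)=0.
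\]
Hence $h$ is a weak solution in $\R^n_+$.

Take $0\le\varphi\in C_c^\infty(\R^{n-1})$, not identically zero and vanishing near the origin. Then $U_\varphi>0$ in $\R^n_+$. The boundary Harnack principle states that two positive solutions which vanish continuously on a boundary ball are comparable near its center (\cite{CFMS}; see \cite{KKPT} for non-symmetric coefficients). Thus $U_\varphi\ge ch$ near the origin. There, and away from $\{x_1=0\}$, both functions are smooth up to the boundary. Therefore
\[
|\partial_\nu U_\varphi|=(1+M^2)\,\partial_yU_\varphi(\cdot,0)\ge c|x_1|^{-1/2}
\]
near the origin, and $\partial_\nu U_\varphi\notin L^2(\R^{n-1})$.
\end{proof}

\section{Proof of Theorem \ref{thm:equiv}}\label{sec:equiv}

We prove that (b) implies (a) in a localized form, which will be needed in Section \ref{sec:main}. Write $K_R:=(-R,R)^n$.

\begin{definition}
A \emph{chart of type $(B_0,\delta,R)$} for $L=-v^{-1}\dv(A\nabla)$ is a smooth diffeomorphism $\Psi$ from $\R^n$ onto an open subset of $\R^n$ such that, for some constants $c_1,c_2>0$ and a.e.\ in $K_R$,
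\[
|\det D\Psi|\,(D\Psi)^{-1}(A\circ\Psi)(D\Psi)^{-T}=c_1B_0,\qquad|\det D\Psi|\,(v\circ\Psi)=c_2\,e^{-y/\delta}.
\]
\end{definition}

In other words, $\Psi$ transforms $L$ on $\Psi(K_R)$ into a multiple of $L_\delta$ on $K_R$.

\begin{proposition}\label{prop:chart}
Let $L^{(N)}$, $N\ge1$, be operators as in the introduction, with weights $v_N,W_N$ and common constants $\lambda,\Lambda$. Assume that $L^{(N)}$ has a chart $\Psi_N$ of type $(B_0,\delta_N,N)$, where $\delta_N\to0$, and that for some $C_0\ge1$ and all $N$,
\begin{equation}\label{localKato}
\big\|\sqrt{L^{(N)}}f\big\|_{v_N}\le C_0\|\nabla f\|_{W_N},\qquad f\in C_c^\infty(\Psi_N(K_N)).
\end{equation}
Then \eqref{Rellich} holds.
\end{proposition}

Taking $L^{(N)}=L_{1/N}$ and $\Psi_N$ equal to the identity, we see that (b) implies (a).

\subsection{Proof of Proposition \ref{prop:chart}}
Fix $0\ne\varphi\in C_c^\infty(\R^{n-1})$. Let $F(x)=\varphi(x')\chi(y)$, where $\chi\in C_c^\infty(-3,T+3)$ satisfies $0\le\chi\le1$, $|\chi'|\le1$, and $\chi=1$ on $[-1,T+1]$. We fix $T$ so large that $\|\nabla F\|_2^2\lesssim T\|\nabla\varphi\|_2^2$.

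\medskip
\noindent\textbf{Step 1: Choice of a good level.}
Let $N$ be large, so that $\supp F\subset K:=K_N$, and drop $N$ from the notation. Let $f=F\circ\Psi^{-1}$, extended by zero. For $s\in\R$ define $r=r(s)$ by $c_2r^{-2}=c_1\delta^{-2}e^{s/\delta}$, and set
\[
Z_s:=(z_rf)\circ\Psi,\qquad\rho_s(x):=\delta^{-2}e^{(s-y)/\delta}.
\]
Changing variables in \eqref{zr} and in the first estimate of Lemma \ref{lem:split}, we get
\begin{gather}
\int_KB_0\nabla(F-Z_s)\cdot\overline{\nabla G}\,dx=\int_K\rho_sZ_s\overline G\,dx,\qquad G\in W_0^{1,2}(K),\label{eqZ}\\
\int_K\big(|\nabla Z_s|^2+\rho_s|Z_s|^2\big)\,dx\lesssim\|\nabla F\|_2^2.\label{enZ}
\end{gather}
Also, $c_1\int_K\rho_s|Z_s|^2dx\le\|\Theta_rf\|_v^2$, $\|\nabla f\|_W^2\approx c_1\|\nabla F\|_2^2$, and $dr/r=-ds/(2\delta)$. Hence Proposition \ref{prop:abstract}(i) and \eqref{localKato} give
\[
\int_0^T\Big(\frac1\delta\int_K\rho_s|Z_s|^2\,dx\Big)\,ds\lesssim C_0^2\,T\,\|\nabla\varphi\|_2^2 .
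\]
By Fatou's lemma there are $s\in(0,T)$ and a subsequence of $N$'s along which
\begin{equation}\label{good}
\frac1\delta\int_K\rho_s|Z_s|^2\,dx\lesssim C_0^2\|\nabla\varphi\|_2^2 .
\end{equation}
We fix this $s$ and write $Z=Z_s$, $\rho=\rho_s$.

\medskip
\noindent\textbf{Step 2: The limit of the resolvents.}
Note that $\rho\ge\delta^{-2}$ on $\{y<s\}$. By \eqref{enZ}, along a further subsequence $Z$ converges weakly in $W^{1,2}_{\rm loc}(\R^n)$ to a function $Z_\infty$ such that $\nabla Z_\infty\in L^2(\R^n)$ and $Z_\infty=0$ on $\{y<s\}$. On the other hand, $\rho\to0$ uniformly on compact subsets of $\{y>s\}$. So \eqref{eqZ} shows that $F-Z_\infty$ is a solution in that half-space. It has finite energy and trace $\varphi$, and therefore
\begin{equation}\label{limitZ}
(F-Z_\infty)(x',y)=U_\varphi(x',y-s),\qquad y>s.
\end{equation}

\medskip
\noindent\textbf{Step 3: The conormal derivative.}
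Fix $\psi\in C_c^\infty(\R^n)$ and let $S_j=\{|y-s|<j\delta\}$. For large $N$, choose $\zeta\in C_c^\infty(S_2\cap K)$ with $0\le\zeta\le1$, $\zeta=1$ on $S_1\cap\supp\psi$, and $|\nabla\zeta|\lesssim\delta^{-1}$. Take $G=\zeta^2Z$ in \eqref{eqZ}. Since $\rho\approx\delta^{-2}$ and $F=\varphi$ on $S_2$, Caccioppoli's argument and \eqref{good} yield
\begin{equation}\label{Cacc}
\frac1\delta\int_{S_1\cap\supp\psi}|\nabla(F-Z)|^2\,dx\lesssim\frac1\delta\int_{S_2}|\nabla F|^2\,dx+\frac1\delta\int_K\rho|Z|^2\,dx\lesssim C_0^2\|\nabla\varphi\|_2^2 .
\end{equation}
Next let $\eta(y)=\min\{1,(y-s)^+/\delta\}$ and take $G=\eta\psi$ in \eqref{eqZ}. By the Cauchy--Schwarz inequality, \eqref{good} and \eqref{Cacc},
\begin{align*}
\Big|\int_K\eta\,B_0\nabla(F-Z)\cdot\overline{\nabla\psi}\,dx\Big|
&\lesssim\int_{\{y>s\}}\rho|Z||\psi|\,dx+\frac1\delta\int_{S_1}|\nabla(F-Z)||\psi|\,dx\\
&\lesssim C_0\|\nabla\varphi\|_2\Big(\frac1\delta\int_{\R^n}e^{-|y-s|/\delta}|\psi|^2\,dx\Big)^{1/2}.
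\end{align*}
Letting $N\to\infty$ and using \eqref{limitZ}, we obtain
\[
|\langle\partial_\nu U_\varphi,\psi(\cdot,s)\rangle|\lesssim C_0\|\nabla\varphi\|_2\,\|\psi(\cdot,s)\|_2 .
\]
As $\psi$ is arbitrary, this is \eqref{Rellich}.\qed

\subsection{Proof that (a) implies (b)}
By density, \eqref{Rellich} holds for all $\varphi\in W^{1,2}(\R^{n-1})$. We first record a consequence.

\begin{claim}\label{claim:Lip}
For $\varphi\in W^{1,2}(\R^{n-1})$ and $b>0$ we have $\|U_\varphi(\cdot,b)-\varphi\|_2\lesssim b\,\|\nabla\varphi\|_2$.
\end{claim}

\begin{proof}
On $\{y>-b\}$ let $Y(x',y)=U_\varphi(x',y+b)-U_\varphi(x',y^+)$. This function has finite energy and zero trace. Since $B_0$ is independent of $y$, its first term is a solution. Hence, for $\psi\in C_c^\infty(\{y>-b\})$,
\[
\int B_0\nabla Y\cdot\overline{\nabla\psi}\,dx=-\int_{\{-b<y<0\}}\big(B_0(\nabla\varphi,0)\cdot\overline{\nabla\psi}+\partial_\nu U_\varphi\,\overline{\partial_y\psi}\big)\,dx,
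\]
where we wrote $\psi(\cdot,0)=\int_{-b}^0\partial_y\psi\,dy$. By ellipticity and \eqref{Rellich}, $\|\nabla Y\|_2\lesssim b^{1/2}\|\nabla\varphi\|_2$. Finally, $\|Y(\cdot,0)\|_2\le b^{1/2}\|\partial_yY\|_2$.
\end{proof}

The matrices $B_0(\delta x')$ satisfy (a) with the same constant as $B_0$. After a dilation it is therefore enough to treat $\delta=1$, with a bound depending only on $n$, ellipticity and that constant. So let $v=e^{-y}$ and $W=I$.

In this case $\V=\{g\in L^2(v):\nabla g\in L^2\}$. Indeed, by truncation it suffices to approximate a bounded $g$ in this space. If $n=2$, one uses logarithmic cutoffs. If $n\ge3$, then $g\in L^{2n/(n-2)}$, because $g\in L^2(\{y<0\})$, and one uses ordinary cutoffs.

For $s\in\R$ put $r=e^{-s/2}$, $\rho_s=e^{s-y}$ and $T_s(f)=\|\Theta_rf\|_v$. Then $r^{-1}\|g\|_v=\|\rho_s^{1/2}g\|_2$. By Proposition \ref{prop:abstract}(i) we must show that
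\[
\int_\R T_s(f)^2\,ds\lesssim\|\nabla f\|_2^2,\qquad f\in C_c^\infty(\R^n).
\]
Let $\LL=-\dv(B_0\nabla)$ act in unweighted $L^2(\R^n)$. Write $f=h+U$, where $U=(I+\LL)^{-1}f$ and $h=\LL U$. Lemma \ref{lem:split}, applied to $\LL$ with $r=1$, gives
\begin{equation}\label{hU}
\|h\|_2+\|\nabla h\|_2+\|\nabla U\|_2\lesssim\|\nabla f\|_2 .
\end{equation}
Since $T_s$ is a seminorm on $\dot\V$, we may treat $h$ and $U$ separately.

\medskip
\noindent\textbf{Step 1: Estimate for $h$.}
Using a partition of unity in $y$, write $h=\sum_{j\in\Z}h_j$, where $h_j$ is supported in $\{|y-j|\le1\}$ and $\sum_j\|h_j\|_{W^{1,2}}^2\lesssim\|h\|_{W^{1,2}}^2$. By Lemma \ref{lem:split} and Fatou's lemma we may assume that the sum is finite. For $j<s$ set
\[
\sigma_j:=c_0\,e^{(j-s)/2},\qquad g_j:=\sigma_j\LL(I+\sigma_j^2\LL)^{-1}h_j,
\]
where $c_0>0$ is small. Off the support of $h_j$ we have $g_j=-\sigma_j^{-1}(I+\sigma_j^2\LL)^{-1}h_j$. The off-diagonal estimates for resolvents \cite[Lemma 2.1]{AHLMT} thus give
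\[
\|\one_{\{|y-j|\ge1+l\}}\,g_j\|_2\lesssim\sigma_j^{-1}e^{-cl/\sigma_j}\|h_j\|_2,\qquad l\ge1.
\]
If $c_0\le c/4$, summing over $l$ we obtain
\begin{equation}\label{gj}
\|e^{|y-j|}g_j\|_2\lesssim\|g_j\|_2+\sigma_j\|h_j\|_2 .
\end{equation}

We apply \eqref{split} with $f_0=\sum_{j\ge s}h_j+\sum_{j<s}\sigma_jg_j$, which belongs to $\V$ by \eqref{gj}. Observe that
\[
\LL(h-f_0)=\sum_{j<s}\sigma_j^{-1}g_j,\qquad\sigma_j\,\rho_s^{1/2}=c_0\,e^{(j-y)/2}.
\]
Consequently,
\begin{align*}
T_s(h)^2&\lesssim\|\rho_s^{1/2}f_0\|_2^2+\|\rho_s^{-1/2}\LL(h-f_0)\|_2^2\\
&\lesssim\sum_{j\ge s}e^{s-j}\|h_j\|_2^2+\Big\|\sum_{j<s}e^{|y-j|/2}|g_j|\Big\|_2^2
\lesssim\sum_{j\ge s}e^{s-j}\|h_j\|_2^2+\sum_{j<s}\|e^{|y-j|}g_j\|_2^2 .
\end{align*}
Integrate in $s$, noting that $ds=-2\,d\sigma_j/\sigma_j$. By \eqref{gj}, Proposition \ref{prop:abstract}(i) and the unweighted Kato estimate for $\LL$,
\[
\int_\R T_s(h)^2\,ds\lesssim\sum_j\big(\|h_j\|_2^2+\|\sqrt\LL h_j\|_2^2\big)\lesssim\sum_j\|h_j\|_{W^{1,2}}^2\lesssim\|\nabla f\|_2^2 .
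\]

\medskip
\noindent\textbf{Step 2: Estimate for $U$.}
Almost every $s$ is a Lebesgue point of $y\mapsto\nabla U(\cdot,y)\in L^2(\R^{n-1})$ at which $\varphi_s:=U(\cdot,s)\in W^{1,2}(\R^{n-1})$. For such $s$ define
\[
f_0(x',y):=\one_{\{y>s\}}\big(U(x',y)-U_{\varphi_s}(x',y-s)\big).
\]
Then $\nabla f_0\in L^2(\R^n)$ and, by Claim \ref{claim:Lip},
\[
\|\rho_s^{1/2}f_0\|_2^2\lesssim\|\nabla\varphi_s\|_2^2+\int_0^\infty e^{-b}\|U(\cdot,s+b)-U(\cdot,s)\|_2^2\,db=:I(s)<\infty .
\]
In particular $f_0\in\V$. Since $\LL U=h$, for $g\in C_c^\infty(\R^n)$ we have
\[
\af(U-f_0,g)=\int_{\{y<s\}}h\,\bar g\,dx+\int_{\R^{n-1}}\big((B_0\nabla U)_n(x',s)+\partial_\nu U_{\varphi_s}(x')\big)\,\overline{g(x',s)}\,dx'.
\]
The trace inequality in the slab $\{s-1<y<s\}$ gives $\|g(\cdot,s)\|_2\lesssim\tn{g}_r$. Thus \eqref{split} and \eqref{Rellich} imply
\[
T_s(U)^2\lesssim I(s)+\int_{\{y<s\}}e^{y-s}|h|^2\,dx+\|\nabla U(\cdot,s)\|_2^2 .
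\]
We integrate in $s$ and use $\int_\R\|U(\cdot,s+b)-U(\cdot,s)\|_2^2\,ds\le b^2\|\nabla U\|_2^2$ together with \eqref{hU}. This gives $\int_\R T_s(U)^2\,ds\lesssim\|\nabla f\|_2^2$ and completes the proof of Theorem \ref{thm:equiv}.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The following computation moves an exponential weight from the Hilbert space into the coefficients.

\begin{lemma}\label{lem:chart}
Let $a,d,\delta,R>0$, $b\in\R$, and $\Psi(x',y)=(ax',\,b-d\,e^{-y/\delta})$. Suppose that, for $X\in\Psi(K_R)$,
\[
v(X)=1,\qquad\omega(X)=\frac{b-X_n}{a\delta},\qquad A(X)=W_\omega(X)^{1/2}B_\theta(X)\,W_\omega(X)^{1/2}.
\]
Then $\Psi$ is a chart of type $(B_\theta,\delta,R)$ for $L$.
\end{lemma}

\begin{proof}
On $K_R$ we have $\partial_y\Psi_n=(b-\Psi_n)/\delta=a\,\omega\circ\Psi$. With $\omega$ evaluated at $\Psi(x)$, it follows that
\[
(D\Psi)^{-1}W_\omega^{1/2}=a^{-1}\omega^{-1/2}I,\qquad\det D\Psi=a^n\omega=a^{n-1}d\,\delta^{-1}e^{-y/\delta}.
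\]
Since $B_\theta\circ\Psi=B_\theta$, the definition is satisfied with $c_1=a^{n-2}$ and $c_2=a^{n-1}d/\delta$.
\end{proof}

Note that $W_\omega^{1/2}B_\theta W_\omega^{1/2}$ and its transpose are real and have angle $\theta$.

\subsection{Proof of (i)}
The weight $\omega(X)=\max_i|X_i|$ is comparable to $|X|$, so it belongs to $A_2$ because $n\ge2$. Let $A=W_\omega^{1/2}B_\theta W_\omega^{1/2}$. Given $N\ge1$, take
\[
R=a=N,\qquad\delta=1/N,\qquad b=0,\qquad d=N^2e^{N^2}.
\]
On $\Psi(K_N)$ we have $|X_i|<N^2<-X_n$ for $i<n$, and hence $\omega(X)=-X_n$. By Lemma \ref{lem:chart}, $L$ has a chart of type $(B_\theta,1/N,N)$ for every $N$. If the estimate in (i) held, Proposition \ref{prop:chart} would give \eqref{Rellich} for $B_\theta$, contrary to Lemma \ref{lem:example}.\qed

\subsection{Proof of (ii)}
Let $\varepsilon_0>0$ be small, to be chosen.

\medskip
\noindent\textbf{Step 1: One block.}
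Fix $N\ge1$. We construct $a>0$ and a continuous, compactly supported real function $\beta_N$ on $\R^n$ such that $\|\beta_N\|_{\rm BMO}\le2^{-N}\varepsilon_0$ and
\begin{equation}\label{betaN}
e^{\beta_N(X)}=-\frac{NX_n}a\qquad\text{on}\quad P_N:=(-aN,aN)^{n-1}\times(-e^{N^2},-e^{-N^2}).
\end{equation}
The box $P_N$ is the set $\Psi(K_N)$ of Lemma \ref{lem:chart} for $b=0$, $d=1$ and $\delta=1/N$.

For $0<\kappa<1$ and $\xi$ in $\R^{n-1}$ or $\R^n$, let
\[
\Phi_\kappa(\xi):=\min\big\{1,\ \kappa\log^+(\kappa/|\xi|)\big\}.
\]
This function equals $1$ near the origin and vanishes for $|\xi|\ge\kappa$. It is a $1$-Lipschitz function of $\kappa\log|\xi|$, so $\|\Phi_\kappa\|_{\rm BMO}\lesssim\kappa$. Choose a real $g\in C_c^\infty(\R)$ with $g(X_n)=\log(-X_n)$ on $(-e^{N^2},-e^{-N^2})$, and set
\[
\beta_N(X):=\Phi_\kappa(X')\,g(X_n)+\log(N/a)\,\Phi_{\kappa'}(X/D).
\]
On a cube of side at most $\sqrt\kappa$, the mean oscillation of the first term is at most $C(\kappa\|g\|_\infty+\sqrt\kappa\|g'\|_\infty)$. On a larger cube, the mean of its modulus is at most $2\sqrt\kappa\|g\|_\infty$.

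We choose the parameters in the following order. First, $\kappa$ is so small that the first term has BMO norm at most $2^{-N-1}\varepsilon_0$. Next, $a\le e^{-N^2}$ is so small that $\Phi_\kappa(X')=1$ on $P_N$. Then $\kappa'$ is so small that the second term has BMO norm at most $2^{-N-1}\varepsilon_0$; this norm does not depend on $D$. Finally, $D$ is so large that $\Phi_{\kappa'}(X/D)=1$ on $P_N$. With these choices \eqref{betaN} holds.

\medskip
\noindent\textbf{Step 2: The weight and the matrix.}
For small $\tau_N>0$ and for each sign, consider the similarity $S_N^\pm(X)=\tau_NX\pm2^{-N}e_n$. Put
\[
\beta_N^\pm:=\beta_N\circ(S_N^\pm)^{-1},\qquad P_N^\pm:=S_N^\pm(P_N),\qquad\omega:=\exp\Big(\sum_{N\ge1}(\beta_N^++\beta_N^-)\Big).
\]
We take $\tau_N$ so small that $\|\beta_N^\pm\|_{L^1}\le2^{-N}$, and that $P_N^\pm$ and $\supp\beta_N^\pm$ lie in the ball of center $\pm2^{-N}e_n$ and radius $2^{-N-2}$. These balls are pairwise disjoint. Since $\|\beta_N^\pm\|_\infty$ does not depend on $\tau_N$, Poincar\'e's inequality allows us to require also that
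\begin{equation}\label{Poinc}
\|f\|_2\le\|\nabla f\|_{W_\omega},\qquad f\in C_c^\infty(P_N^\pm).
\end{equation}

The weight $\omega$ is positive and continuous away from the origin, and equals $1$ outside the unit ball. Moreover $\|\log\omega\|_{\rm BMO}\le2\varepsilon_0$. By the John--Nirenberg inequality, $[W_\omega]_{A_2}=[\omega]_{A_2}\le1+C\varepsilon_0<1+\varepsilon$ if $\varepsilon_0$ is small. Define
\[
A:=W_\omega^{1/2}B_\theta W_\omega^{1/2}\quad\text{on }\{X_n>0\},\qquad A:=W_\omega^{1/2}B_\theta^TW_\omega^{1/2}\quad\text{on }\{X_n<0\}.
\]

\medskip
\noindent\textbf{Step 3: Conclusion.}
We apply Lemma \ref{lem:chart} with $R=N$, $\delta=1/N$, $b=\pm2^{-N}$, $d=\tau_N$, and with $\tau_Na$ in place of $a$. By \eqref{betaN}, $L$ has a chart of type $(B_\theta,1/N,N)$ which maps $K_N$ onto $P_N^+$, and $L^*$ has one which maps $K_N$ onto $P_N^-$.

Suppose that $\V\subset D(\sqrt L)$. The closed graph theorem gives
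\[
\|\sqrt Lf\|_2\le C\big(\|f\|_2+\|\nabla f\|_{W_\omega}\big),\qquad f\in\V.
\]
Together with \eqref{Poinc}, this is \eqref{localKato}. Proposition \ref{prop:chart} then contradicts Lemma \ref{lem:example}. Hence $\V\not\subset D(\sqrt L)$. In the same way $\V\not\subset D(\sqrt{L^*})$, which by Proposition \ref{prop:abstract}(ii) means that $D(\sqrt L)\not\subset\V$.\qed

\begin{remark}\label{rem:otherv}
If in Lemma \ref{lem:chart} we have $v=\omega^\gamma$ on $\Psi(K_R)$, with $\gamma>-1$, then $\Psi$ is a chart of type $(B_\theta,\delta/(1+\gamma),R)$. Also, $\omega\ge1$ on all the boxes used above. Hence Theorem \ref{thm:main} holds, with the same proof, in $L^2(v)$ for $v=(\det W_\omega)^{1/n}$ and for $v=\|W_\omega\|$. These correspond to $\gamma=\frac2n-1$ and $\gamma=1$.
\end{remark}

\section{Proof of Theorem \ref{thm:scalar}}\label{sec:scalar}

In this section $W=wI$ with $w\in A_2$, and $v\in A_\infty$. We keep $L$ and $\Theta_r$ for the operators in $L^2(v)$, and we write $L_w=-w^{-1}\dv(A\nabla)$ for the operator in $L^2(w)$. For a cube $Q$ with side $\ell(Q)$, let $C_1(Q)=4Q$ and $C_k(Q)=2^{k+1}Q\setminus2^kQ$ for $k\ge2$. Averages $\fint_{C_k(Q)}\cdots\,dw$ are normalized by $w(2^{k+1}Q)$.

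Besides Theorem \ref{thm:CR}, we use three known facts. First, $v$ and $w$ are doubling, and there is $0<\kappa\le1$ such that for every cube $Q$ and every measurable $E\subset Q$,
\begin{equation}\label{Ainfty}
\frac{v(E)}{v(Q)}\lesssim\Big(\frac{w(E)}{w(Q)}\Big)^\kappa,\qquad\frac{w(E)}{w(Q)}\lesssim\Big(\frac{v(E)}{v(Q)}\Big)^\kappa .
\end{equation}
Second, since $w\in A_p$ for some $p<2$, by \cite{FKS} there are $1<p<2<q<\infty$ such that
\begin{equation}\label{SP}
\Big(\fint_Q\Big|g-\fint_Qg\,dw\Big|^q\,dw\Big)^{1/q}\lesssim\ell(Q)\Big(\fint_Q|\nabla g|^p\,dw\Big)^{1/p}.
\end{equation}
Third, we need the off-diagonal estimates for $L_w$ from \cite{CMR}, including the fact that $q_+(L_w)>2$. After decreasing $q>2$, they give the following. If $g$ is supported in $Q$, $\ell(Q)/2\le s\le\ell(Q)$, $u=e^{-s^2L_w}g$ and $k\ge1$, then
\begin{equation}\label{offdiag}
\Big(\fint_{C_k(Q)}(|u|+s|\nabla u|)^q\,dw\Big)^{\frac1q}+\Big(\fint_{C_k(Q)}|s^2L_wu|^2\,dw\Big)^{\frac12}\lesssim e^{-c4^k}\Big(\fint_Q|g|^2\,dw\Big)^{\frac12}.
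\end{equation}
Factors of the form $2^{Ck}$, which come from doubling, will be absorbed into $e^{-c4^k}$.

For $j\in\Z$, let $\D_j$ be the family of dyadic cubes $Q$ such that
\[
2^j\le\ell(Q)\Big(\frac{v(Q)}{w(Q)}\Big)^{1/2}<2^{j+1}.
\]
The cubes in $\D_j$ may have very different sizes, and may be nested. The next lemma shows that they nevertheless behave like a disjoint family.

\begin{lemma}\label{lem:packing}
Let $\mu\in\{v,w\}$ and $1\le p_0<2$. Uniformly in $j\in\Z$ and $k\ge1$,
\[
\sum_{Q\in\D_j}\mu(Q)\Big(\fint_{2^{k+1}Q}|g|^{p_0}\,d\mu\Big)^{2/p_0}\lesssim\|g\|_{L^2(\mu)}^2 .
\]
\end{lemma}

\begin{proof}
Let $R\in\D_j$, and let $E_i$ be the union of the cubes $Q\in\D_j$ with $Q\subset R$ and $\ell(Q)=2^{-i}\ell(R)$. These cubes are disjoint and satisfy $w(Q)\le4^{-j}\ell(Q)^2v(Q)$. Hence
\[
w(E_i)\le4^{-i-j}\ell(R)^2v(R)\le4^{1-i}w(R),
\]
and $v(E_i)\lesssim4^{-i\kappa}v(R)$ by \eqref{Ainfty}. Summing over $i\ge0$ gives $\sum_{Q\in\D_j,\,Q\subset R}\mu(Q)\lesssim\mu(R)$.

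Passing to maximal cubes in finite subfamilies, we get $\sum_{Q\in\D_j,\,Q\subset E}\mu(Q)\lesssim\mu(E)$ for every measurable set $E$. Integrating over level sets, we deduce that
\[
\sum_{Q\in\D_j}\mu(Q)\inf_QF\lesssim\int F\,d\mu,\qquad F\ge0.
\]
It remains to take $F=(\mathcal M^\mu|g|^{p_0})^{2/p_0}$, where $\mathcal M^\mu$ is the uncentered maximal operator over cubes for the doubling measure $\mu$.
\end{proof}

\begin{lemma}\label{lem:interp}
There is $0<\alpha<1$ such that, for every cube $R$ and every smooth $g$,
\[
\Big(\fint_R|g|^2\,dw\Big)^{1/2}\lesssim a_R+a_R^\alpha\,b_R^{1-\alpha},
\]
where $a_R:=\fint_R|g|\,dv$ and $b_R:=\ell(R)\big(\fint_R|\nabla g|^p\,dw\big)^{1/p}$.
\end{lemma}

\begin{proof}
Write $N_s=(\fint_R|g|^s\,dw)^{1/s}$. By Chebyshev's inequality and \eqref{Ainfty}, we have $w(\{x\in R:|g|>ta_R\})\lesssim t^{-\kappa}w(R)$, and so $N_{\kappa/2}\lesssim a_R$. By \eqref{SP}, $N_q\lesssim b_R+N_2$. H\"older's inequality now gives $N_2\lesssim a_R^\alpha(b_R+N_2)^{1-\alpha}$ for some $\alpha\in(0,1)$. The lemma follows by distinguishing the cases $N_2\le b_R$ and $N_2>b_R$.
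\end{proof}

\subsection{Proof of Theorem \ref{thm:scalar}}
It suffices to show that
\begin{equation}\label{goal}
\int_0^\infty\|\Theta_rf\|_v^2\,\frac{dr}r\lesssim\|\nabla f\|_{L^2(w)}^2,\qquad f\in C_c^\infty(\R^n).
\end{equation}
Indeed, Proposition \ref{prop:abstract}(i) and density then give $\|\sqrt Lf\|_v\lesssim\|\nabla f\|_{L^2(w)}$ on $\V$, and the same holds for $L^*$. Thus $D(\sqrt L)=\V$ by Proposition \ref{prop:abstract}(ii). For $f\in D(L)$ we have $\|\nabla f\|_{L^2(w)}^2\lesssim\Re\af(f,f)\le\|\sqrt Lf\|_v\|\sqrt{L^*}f\|_v$. This gives the reverse inequality, since $D(L)$ is a core for $\sqrt L$.

\medskip
\noindent\textbf{Step 1: Decomposition of $f$.}
For a dyadic cube $Q$, with $\ell=\ell(Q)$, define
\[
m_Q:=4\int_{\ell/2}^{\ell}e^{-s^2L_w}\big(\one_Q\,s^2L_we^{-s^2L_w}f\big)\frac{ds}s,\qquad
\gamma_Q^2:=\int_{\ell/2}^\ell\int_Q|sL_we^{-s^2L_w}f|^2\,dw\,\frac{ds}s.
\]
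The quadratic estimates for $L_w$ (see \cite{Mc86}) and Theorem \ref{thm:CR} yield
\begin{equation}\label{gamma}
\sum_Q\gamma_Q^2\lesssim\|\sqrt{L_w}f\|_{L^2(w)}^2\lesssim\|\nabla f\|_{L^2(w)}^2 .
\end{equation}
By \eqref{offdiag},
\begin{equation}\label{mol}
\Big(\fint_{C_k(Q)}\Big(\frac{|m_Q|}\ell+|\nabla m_Q|\Big)^q\,dw\Big)^{\frac1q}+\Big(\fint_{C_k(Q)}|\ell L_wm_Q|^2\,dw\Big)^{\frac12}\lesssim\frac{e^{-c4^k}\gamma_Q}{w(Q)^{1/2}}.
\end{equation}
The sum of the $m_Q$ with $2^{-N}<\ell(Q)\le2^N$ converges in $W^{1,2}(w)$, and it equals $e^{-2\cdot4^{-N}L_w}f-e^{-2\cdot4^NL_w}f$. By Theorem \ref{thm:CR}, the gradient of this function tends to $\nabla f$ in $L^2(w)$ as $N\to\infty$. In view of Lemma \ref{lem:split} and Fatou's lemma, it is therefore enough to bound the left side of \eqref{goal} with $f$ replaced by $\sum_{Q\in\mathcal F}m_Q$, uniformly over finite families $\mathcal F$. Set
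\[
f_j:=\sum_{Q\in\mathcal F\cap\D_j}m_Q,\qquad\Gamma_j^2:=\sum_{Q\in\D_j}\gamma_Q^2 .
\]
We shall prove that, for some $\eta>0$,
\begin{equation}\label{ortho}
\|\Theta_rf_j\|_v\lesssim\min\{r2^{-j},\,2^j/r\}^\eta\;\Gamma_j,\qquad r>0,\ j\in\Z.
\end{equation}
Schur's lemma then gives $\int_0^\infty\|\Theta_r\sum_jf_j\|_v^2\,\frac{dr}r\lesssim\sum_j\Gamma_j^2$, and \eqref{goal} follows from \eqref{gamma}.

\medskip
\noindent\textbf{Step 2: Proof of \eqref{ortho} for $r\le2^j$.}
Let $g\in C_c^\infty(\R^n)$ with $\tn{g}_r\le1$. We have $\af(m_Q,g)=\int L_wm_Q\,\bar g\,dw$. So \eqref{mol} and the Cauchy--Schwarz inequality imply
\[
|\af(f_j,g)|\lesssim\Gamma_j\sum_{k\ge1}e^{-c4^k}\bigg(\sum_{Q\in\D_j}\frac{w(Q)}{\ell(Q)^2}\fint_{2^{k+1}Q}|g|^2\,dw\bigg)^{1/2}.
\]
Recall that $w(Q)\ell(Q)^{-2}\le4^{-j}v(Q)$ for $Q\in\D_j$. By Lemma \ref{lem:packing}, used first for $v$ and then for $w$,
\[
\sum_{Q\in\D_j}\frac{w(Q)}{\ell(Q)^2}\,a_{2^{k+1}Q}^2\lesssim4^{-j}\|g\|_v^2\le(r2^{-j})^2,\qquad
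\sum_{Q\in\D_j}\frac{w(Q)}{\ell(Q)^2}\,b_{2^{k+1}Q}^2\lesssim4^k .
\]
Lemma \ref{lem:interp} and H\"older's inequality now give $|\af(f_j,g)|\lesssim(r2^{-j})^\alpha\Gamma_j$. We conclude by \eqref{split} with $f_0=0$.

\medskip
\noindent\textbf{Step 3: Proof of \eqref{ortho} for $r>2^j$.}
The functions $m_Q$ need not belong to $L^2(v)$, so we truncate them. Let $H=(r2^{-j})^{1/2}$. For each $Q$ take a smooth partition of unity $\{\phi_k\}_{k\ge1}$ with $|\nabla\phi_k|\lesssim1/\ell(Q)$, $\supp\phi_1\subset4Q$, and $\supp\phi_k\subset2^{k+1}Q\setminus2^{k-1}Q$ for $k\ge2$. By \eqref{mol}, the function $m_{Q,k}:=\phi_km_Q$ satisfies
\[
\Big(\fint_{2^{k+1}Q}\Big(\frac{|m_{Q,k}|}{\ell(Q)}+|\nabla m_{Q,k}|\Big)^q\,dw\Big)^{1/q}\le\epsilon_{Q,k}:=\frac{Ce^{-c4^k}\gamma_Q}{w(Q)^{1/2}}.
\]
Let $m'_{Q,k}$ be the composition of $m_{Q,k}$ with the nearest point projection of $\mathbb C$ onto the disc $\{|z|\le H\ell(Q)\epsilon_{Q,k}\}$, and let $m''_{Q,k}=m_{Q,k}-m'_{Q,k}$. The function $m'_{Q,k}$ is bounded, compactly supported and in $W^{1,2}(w)$. By mollification it belongs to $\V$. The series
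\[
f_j':=\sum_{Q\in\mathcal F\cap\D_j}\sum_{k\ge1}m'_{Q,k}
\]
converges absolutely in $\V$. For $G\in L^2(v)$, the definition of $\D_j$ gives
\[
\int|m'_{Q,k}||G|\,dv\lesssim H2^je^{-c4^k}\gamma_Q\,v(Q)^{1/2}\fint_{2^{k+1}Q}|G|\,dv .
\]
Summing over $Q$ and $k$, and using Lemma \ref{lem:packing} and duality, we get $\|f_j'\|_v\lesssim H2^j\Gamma_j$.

Next, $|\nabla m''_{Q,k}|\le2|\nabla m_{Q,k}|$, and $\nabla m''_{Q,k}$ vanishes a.e.\ outside the set where $|m_{Q,k}|>H\ell(Q)\epsilon_{Q,k}$. This set has $w$-measure at most $H^{-q}w(2^{k+1}Q)$. Fix $2<q_1<q$ and let $\beta=q/q_1-1>0$. H\"older's inequality gives $(\fint_{2^{k+1}Q}|\nabla m''_{Q,k}|^{q_1}dw)^{1/q_1}\le2H^{-\beta}\epsilon_{Q,k}$. Hence, for $G\in L^2(w)$,
\[
\int|\nabla m''_{Q,k}||G|\,dw\lesssim H^{-\beta}e^{-c4^k}\gamma_Q\,w(Q)^{1/2}\Big(\fint_{2^{k+1}Q}|G|^{q_1'}\,dw\Big)^{1/q_1'}.
\]
Since $q_1'<2$, Lemma \ref{lem:packing} and duality give $\|\nabla(f_j-f_j')\|_{L^2(w)}\lesssim H^{-\beta}\Gamma_j$. Finally, \eqref{split} with $f_0=f_j'$ yields
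\[
\|\Theta_rf_j\|_v\lesssim\big(H2^j/r+H^{-\beta}\big)\Gamma_j=\big(H^{-1}+H^{-\beta}\big)\Gamma_j .
\]
This proves \eqref{ortho}, and with it Theorem \ref{thm:scalar}.\qed

\begin{remark}\label{rem:doubling}
If $n\ge3$, the constants in Theorem \ref{thm:scalar} cannot be bounded in terms of the doubling constant of $v$, even for $w\equiv1$ and $A=B_\theta$.

To see this, let $\pi$ be the $n$-fold product of the $1$-periodic triadic Bernoulli measure with probabilities $(\epsilon,1-2\epsilon,\epsilon)$. This measure is doubling. For small $\epsilon$ it is carried by a set of dimension less than $n-2$, which has zero capacity. Let $\pi_k\to\pi$ be mollifications of $\pi$, and put
\[
\mu_N:=\exp\big(-N\max\{-N,\min\{y,N\}\}\big),\qquad v_{N,k}:=\mu_N+M_N\pi_k .
\]
Each $v_{N,k}$ is bounded above and below. The weight $\mu_N$ is uniformly doubling on cubes of side at most $1/N$, and on larger cubes $\mu_N(2Q)\le M_N\pi_k(Q)$ if $M_N$ is large. So the weights $v_{N,k}$ are doubling uniformly in $N$ and $k$.

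Every $g\in C_c^\infty$ can be approximated in $W^{1,2}$ by functions $\tilde g\in C_c^\infty$ with $\int|\tilde g|^2d\pi$ arbitrarily small. Test \eqref{zr} with such $\tilde g$ and use Lemma \ref{lem:split}. It follows that, as $k\to\infty$, the function $z_rf$ for the weight $v_{N,k}$ converges weakly in $W^{1,2}$ to the one for $\mu_N$. By Fatou's lemma, a uniform estimate \eqref{goal} for the $v_{N,k}$ would imply a uniform one for the $\mu_N$. This is impossible by Proposition \ref{prop:chart} and Lemma \ref{lem:example}.
\end{remark}

\end{document}
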